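\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{lemB}{Lemma B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Index}{Index}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Area comparison for scalar curvature on non-spin four-manifolds}
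\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C21, 53C24, 53C27, Secondary 58J20, 11H55}
\keywords{Scalar curvature, area non-increasing maps, Llarull's theorem,
projective vector bundles, characteristic vectors}
\maketitle

\begin{abstract}
The sharp comparison theorems of Llarull and Goette--Semmelmann for area
non-increasing maps carry a spin hypothesis, and Gromov has asked whether it
is needed. We remove it in dimension four for all maps of nonzero degree whose
kernel on second homology is definite. In particular, Llarull's theorem holds
for area non-increasing maps from every definite four-manifold to $S^4$. We
also treat K\"ahler targets of positive Ricci curvature, and obtain a sharp
K-area inequality for line bundles of positive square when $b^+=1$. The
question for indefinite kernels and in higher dimensions is not settled here.
\end{abstract}

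\tableofcontents

\section*{Introduction}

In the 1990's, Gromov \cite{G96} and Llarull \cite{L98} showed that a positive
lower bound on scalar curvature limits the size of a spin manifold as measured
by areas of surfaces. Llarull's theorem is the sharp comparison with the round
sphere. Goette and Semmelmann extended it to targets with nonnegative
curvature operator \cite{GS02} and to K\"ahler targets of positive Ricci
curvature \cite{GS01}. Listing \cite{Li10} gave a scale invariant form of such
estimates, and Bettiol and Goodman \cite{BG24} weakened the curvature
condition in dimension four. The statement that concerns us is the following.

Let $f:X\to N$ be a smooth map of nonzero degree between closed connected
oriented Riemannian manifolds of the same dimension. Write
\[
h_f=\|\Lambda^2df\|:X\to[0,\infty)
\]
for the pointwise operator norm, so that $f$ is \emph{area non-increasing}
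exactly when $h_f\le1$. Suppose that $N$ has nonnegative curvature operator,
that $\chi(N)\neq0$, and that $0<2\Ric_N<\scal_N$. If $f$ is area
non-increasing and $\scal_X\ge\scal_N\circ f$, then $f$ is a Riemannian
covering \cite{GS02}, provided that
\begin{equation}\label{spin}
w_2(X)=f^*w_2(N).
\end{equation}
For $N=S^4$, condition \eqref{spin} says that $X$ is spin.

Whether comparison theorems for areas survive without a spin hypothesis is a
question of Gromov, see \cite{G96,G23}. For \emph{distance} non-increasing
maps one can use minimal hypersurfaces and $\mu$-bubbles, and Cecchini, Wang,
Xie and Zhu \cite{CWXZ} removed the spin hypothesis for such maps to $S^4$.
Their method needs a bound on $df$, which a bound on $\Lambda^2df$ does not
give. Dimension four is the first in which the question arises. To our
knowledge it has been open there even for maps $\CP^2\to S^4$.

In this paper we answer it in dimension four for all maps such that
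\begin{equation}\label{definite}
\text{the intersection form is definite on }\
\ker\big(f_*:H_2(X;\R)\to H_2(N;\R)\big).
\end{equation}
Either sign is allowed, and the zero space counts as definite. We prove that
the theorem above, together with Listing's form of the estimate, holds under
\eqref{definite} with no condition on $w_2$ or on the fundamental group
(Theorem \ref{main}). This covers all maps of nonzero degree from definite
four-manifolds to $S^4$, and all blow-down maps. We prove the corresponding
result for K\"ahler targets (Theorem \ref{kahler}), and a sharp form of
Gromov's K-area inequality for line bundles of positive square on manifolds
with $b^+=1$ (Theorem \ref{karea}). This falls short of the whole question: we
prove nothing about indefinite kernels or about dimensions greater than four.

When \eqref{spin} fails, the bundle of twisted spinors used in
\cite{L98,GS02} is only a projective bundle. It becomes an honest bundle after
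tensoring with the square root of a line bundle $L$, but the curvature of $L$
then enters an estimate that has no room to spare. We arrange that the
unwanted curvature is anti-self-dual, so that positive spinors do not see it.
This gives no control of negative spinors, so the index must be
\emph{positive}, and not merely nonzero. Making it positive is a problem about
the intersection lattice. When $b^+=1$, the usable line bundles depend on the
unknown metric. We deal with this by finding an arithmetic progression of
spin$^c$ structures, all of positive index, that contains a usable one for
every metric.

Several ingredients come from elsewhere. The pointwise curvature estimates are
those of \cite{L98,GS01,GS02,Li10}, and we include their short proofs.
Anti-self-dual connections on line bundles with short characteristic Chern
class appear in the Seiberg--Witten proof of Donaldson's diagonalization
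theorem, which rests on a theorem of Elkies \cite{E95}. Scalar curvature
estimates in which only the self-dual part of a Chern class matters were used
for Yamabe invariants by LeBrun \cite{LB97} and Gursky--LeBrun \cite{GL98}.
Our lattice argument uses the extension of Elkies' theorem by Owens and Strle
\cite{OS12}.

Section 1 sets up Dirac operators twisted by projective bundles. Sections 2
and 3 treat the cases $b^+=0$ and $b^+=1$. Section 4 combines them and gives
examples. The lattice theory is in the Appendix.

\section{Projective bundles and anti-self-dual twists}

This section fixes notation and isolates the two analytic facts that we use.
All manifolds are smooth, closed, connected, oriented, Riemannian and of
dimension four, and all maps are smooth. We write $\chi$ for the Euler
characteristic and $\sigma=b^+-b^-$ for the signature. The lattice
$\Lambda_X=H^2(X;\Z)/\text{torsion}$ is unimodular for the intersection
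product.

\subsection{Projective vector bundles}
A \emph{projective bundle} with twist $w\in H^2(X;\Z_2)$ is given by local
Hermitian bundles with connection, whose gluing maps satisfy the cocycle
condition up to signs representing $w$ (cf.\ \cite{BCMMS,MMS06}). The spinor
bundles $S^\pm_X$ have twist $w_2(X)$. The square root $L^{1/2}$ of a line
bundle has twist $c_1(L)\bmod 2$. Twists add under tensor product. The
curvature $R^E$ of a projective bundle $E$ is a globally defined form with
values in $\mathrm{End}(E)$, and so the twisted Chern character
$\Ch(E)=\Tr\exp(\frac{i}{2\pi}R^E)$ is globally defined.

If $E$ has twist $w_2(X)$, then the signs in the gluing maps can be chosen so
that $S_X\otimes E$ is an ordinary Clifford module. Its Dirac operator
$D_E:C^\infty(S^+_X\otimes E)\to C^\infty(S^-_X\otimes E)$ satisfies the
Atiyah--Singer and Lichnerowicz formulas \cite[Chapters 3 and 4]{BGV}
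\begin{align}
\Index D_E&=\int_X\hat A(X)\Ch(E),\label{index}\\
D_E^*D_E&=\nabla^*\nabla+\tfrac14\scal_X+\cK_E,\qquad
\cK_E=\sum_{i<j}\gamma(e^i\wedge e^j)\otimes R^E(e_i,e_j).\label{lich}
\end{align}
Here $\gamma$ is Clifford multiplication, normalized so that
$\gamma(e^i\wedge e^j)=\gamma(e^i)\gamma(e^j)$ for $i\ne j$ in an orthonormal
coframe. We always regard $\cK_E$ as an endomorphism of $S_X^+\otimes E$.

For a real two-form $\beta$, the operator $\gamma(\beta)$ is skew-adjoint and
\begin{equation}\label{square}
\gamma(\beta)^2=-|\beta|^2+\gamma(\beta\wedge\beta).
\end{equation}
On $S_X^+$ it depends only on the self-dual part $\beta^+$, and it is
invertible there if $\beta^+\neq0$.

Every oriented four-manifold is spin$^c$, so $w_2(X)$ has an integral lift. By
Wu's formula, the images of these lifts in $\Lambda_X$ are exactly the
\emph{characteristic vectors}, that is, the vectors $c$ with
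$c\cdot v\equiv v^2 \pmod 2$ for all $v\in\Lambda_X$.

\subsection{Two lemmas}

\begin{lemma}\label{asd}
Let $L$ be a Hermitian line bundle on $X$ and $\varphi$ a closed real
two-form. Suppose that $c_1(L)-[\varphi]$ pairs to zero with every self-dual
harmonic form. Then $L$ has a unitary connection with
$(\frac{i}{2\pi}R^L)^+=\varphi^+$.
\end{lemma}

\begin{proof}
The harmonic representative $\eta$ of $c_1(L)-[\varphi]$ is anti-self-dual.
The closed form $\varphi+\eta$ represents $c_1(L)$, so it equals
$\frac{i}{2\pi}R^L$ for some unitary connection.
\end{proof}

\begin{lemma}\label{bochner}
Let $E$ be a projective bundle with twist $w_2(X)$ and $\Index D_E>0$. Let $u$
be a continuous function with $\cK_E\ge-u/4$ and $\scal_X\ge u$. Then
$\scal_X=u$, and $S^+_X\otimes E$ has a parallel section $\psi$ of unit length
with $\langle\cK_E\psi,\psi\rangle=-u/4$ everywhere.
\end{lemma}

\begin{proof}
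Since the index is positive, there is $\psi\ne0$ with $D_E\psi=0$. By
\eqref{lich},
\[
0=\int_X|\nabla\psi|^2+\tfrac14(\scal_X-u)|\psi|^2
+\langle(\cK_E+u/4)\psi,\psi\rangle .
\]
The three terms are nonnegative, so each vanishes identically. In particular
$\psi$ is parallel, and hence has constant nonzero length.
\end{proof}

We also record a fact of linear algebra. Let $\mu_1,\dots,\mu_4\ge0$ be the
singular values of $df$ at a point. Those of $\Lambda^2df$ are the products
$\mu_i\mu_j$ with $i<j$. If these are all at most $1$ and
$\mu_1\mu_2\mu_3\mu_4=1$, then they all equal $1$, and so every $\mu_i$ equals
$1$. Thus
\begin{equation}\label{isom}
h_f\le1\ \text{ and }\ |\det df|=1\quad\Longrightarrow\quad
df\text{ is an isometry.}
\end{equation}

\section{Area comparison when \texorpdfstring{$b^+=0$}{b+ = 0}}

In this section the twisting bundle is the pull-back of the positive spinor
bundle of $N$, corrected by the square root of an anti-self-dual line bundle.

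\subsection{The curvature estimate}
Let $\cR$ be the curvature operator of $N$, and suppose that $\cR\ge0$. At a
given point of $N$, choose an orthonormal basis $\alpha_1,\dots,\alpha_6$ of
two-forms with $\cR\alpha_a=r_a\alpha_a$. Then
\begin{equation}\label{bianchi}
r_a\geq 0,\qquad \sum_a r_a=\tfrac12\scal_N,\qquad
\sum_a r_a\,\alpha_a\wedge\alpha_a=0,
\end{equation}
the last equation being the first Bianchi identity.

\begin{lemma}[cf.\ \cite{GS02,Li10}]\label{estimate}
Let $E=f^*S_N^+\otimes L^{1/2}$, where $L$ has anti-self-dual curvature. Then
\[
\cK_E\ge-\tfrac14\,h_f\,\scal_N\circ f .
\]
If $h_f=1$ at a point and the bound is attained there on a nonzero spinor,
then $|f^*\alpha_a|=1$ at that point whenever $r_a>0$.
\end{lemma}

\begin{proof}
The curvature of $L$ acts as zero on $S_X^+$. The usual formula for the
curvature of the spinor bundle therefore gives
\[
\cK_E=-\frac12\sum_a r_aA_aB_a,\qquad
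A_a=\gamma(f^*\alpha_a)\otimes1,\quad B_a=1\otimes\gamma(\alpha_a).
\]
This vanishes where $h_f=0$. Suppose $h=h_f>0$. The operators $A_a$ and $B_a$
are skew-adjoint and commute, so $(h^{-1/2}A_a+h^{1/2}B_a)^2\le0$. Using
\eqref{square} and \eqref{bianchi}, we get
\[
\cK_E\ \ge\ \frac14\sum_a r_a\big(h^{-1}A_a^2+hB_a^2\big)
=-\frac14\sum_a r_a\big(h^{-1}|f^*\alpha_a|^2+h\big).
\]
Both claims follow, because $|f^*\alpha_a|\le h$.
\end{proof}

\subsection{The comparison theorem}

\begin{theorem}\label{zero}
Let $b^+(X)=0$ and let $f:X\to N$ have degree $d>0$. Suppose that $N$ has
nonnegative curvature operator and that $2\chi(N)+3\sigma(N)>0$.

(i) If $\scal_X\ge h_f\,\scal_N\circ f$, then equality holds everywhere.

(ii) If $h_f\le1$, $\scal_X\ge\scal_N\circ f$ and $0<2\Ric_N<\scal_N$, then
$f$ is a Riemannian covering.
\end{theorem}

\begin{proof}
(i) Since $X$ and $N$ are spin$^c$, the class $w_2(X)+f^*w_2(N)$ has an
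integral lift $c$. By Donaldson's theorem \cite{D87}, a definite intersection
form of a closed oriented smooth four-manifold is diagonalizable over $\Z$,
whatever the fundamental group. After adding an element of $2H^2(X;\Z)$ to
$c$, we may assume that its coordinates in a diagonal basis of $\Lambda_X$ are
all $0$ or $1$. Then
\[
c^2\ge-b_2(X)=\sigma(X).
\]
Let $L$ be a line bundle with $c_1(L)=c$. As $b^+(X)=0$, Lemma \ref{asd} with
$\varphi=0$ gives it a connection with anti-self-dual curvature. The
projective bundle $E=f^*S_N^+\otimes L^{1/2}$ has twist $w_2(X)$. Concretely,
$S_X\otimes E$ is the tensor product of a spin$^c$ spinor bundle of $X$ with
the pull-back of a positive spin$^c$ spinor bundle of $N$.

We have $\Ch(S_N^+)=2+\frac14p_1(\Lambda^+N)$ and
$\int_Np_1(\Lambda^+N)=2\chi(N)+3\sigma(N)$. Hence \eqref{index} gives
\begin{equation}\label{indexzero}
\Index D_E=\frac{c^2-\sigma(X)}{4}+d\,\frac{2\chi(N)+3\sigma(N)}{4}>0 .
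\end{equation}
Now apply Lemmas \ref{estimate} and \ref{bochner} with
$u=h_f\,\scal_N\circ f$.

(ii) The hypothesis of (i) holds. Since $\scal_N>0$, the equality in (i)
forces $h_f=1$ everywhere. By Lemma \ref{bochner}, the bound of Lemma
\ref{estimate} is attained at every point $x\in X$.

Choose orthonormal frames at $x$ and $f(x)$ in which $df$ is diagonal with
entries $\mu_i\ge0$, and let $e_1,\dots,e_4$ be the frame at $f(x)$. Let
$\Gamma$ be the graph on $\{1,2,3,4\}$ whose edges are the pairs with
$\mu_i\mu_j=1$. By the equality case of Lemma \ref{estimate}, the image of
$\cR$ lies in the span of the $e^i\wedge e^j$ with $ij$ an edge of $\Gamma$.
So the plane $e_i\wedge e_j$ has zero sectional curvature whenever $ij$ is not
an edge.

Suppose that $\Gamma$ has no two disjoint edges. Then either all its edges
contain one vertex, say $1$, or all of them avoid one vertex, say $4$. In the
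first case $2\Ric_N(e_1,e_1)=\scal_N$, and in the second $\Ric_N(e_4,e_4)=0$.
Both are excluded. Hence $\Gamma$ has two disjoint edges, and $|\det df|=1$.
By \eqref{isom}, $f$ is a local isometry. Since $X$ is closed, $f$ is a
Riemannian covering.
\end{proof}

\section{Area comparison when \texorpdfstring{$b^+=1$}{b+ = 1}}

When $b^+(X)=1$, a generic metric admits no anti-self-dual connection on a
line bundle with nonzero real Chern class. In this section we instead make the
self-dual curvature a multiple, with factor in $[-1,1]$, of the self-dual part
of a given form.

\subsection{Admissible classes}

\begin{definition}
Let $\Lambda$ be a unimodular lattice of signature $(1,k)$, and put
$\sigma=1-k$. A vector $\kappa\in\Lambda$ with $\kappa^2>0$ is
\emph{admissible} if there is a characteristic vector $c_0$ such that
\[
(c_0+2j\kappa)^2>\sigma\qquad\text{for all }j\in\Z .
\]
\end{definition}

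The definition involves no metric, but it has the following consequence for
every metric.

\begin{proposition}\label{progression}
Let $b^+(X)=1$, and let $\varphi$ be a closed two-form representing an
admissible class $\kappa\in\Lambda_X$. Then there are $t\in[-1,1]$ and a
projective line bundle $E$ with twist $w_2(X)$ such that
\[
\Index D_E>0,\qquad \cK_E=-\pi i\,t\,\gamma(\varphi).
\]
\end{proposition}

\begin{proof}
Let $\omega$ span the self-dual harmonic forms. The orthogonal complement of
$[\omega]$ is negative definite, so $\kappa\cdot[\omega]\ne0$. Choose $j\in\Z$
such that
\[
t=\frac{c_0\cdot[\omega]}{\kappa\cdot[\omega]}+2j\in[-1,1],
\]
and put $c=c_0+2j\kappa$. Then $(c-t\kappa)\cdot[\omega]=0$. Let $L$ be a line
bundle whose Chern class lifts $w_2(X)$ and maps to $c$. By Lemma \ref{asd} it
has a connection with $(\frac{i}{2\pi}R^L)^+=t\varphi^+$. For $E=L^{1/2}$ we
have $R^E=\frac12R^L$, which gives the formula for $\cK_E$. Finally,
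$\Index D_E=(c^2-\sigma(X))/8>0$.
\end{proof}

Let $N$ be a K\"ahler surface of positive Ricci curvature, with its complex
orientation. It has no nonzero holomorphic forms of positive degree. Hence
$b^+(N)=1$, and Noether's formula gives
\begin{equation}\label{noether}
c_1(N)^2=\sigma(N)+8>0 .
\end{equation}

\begin{proposition}\label{pullback}
Let $N$ be as above, let $b^+(X)=1$, and let $f:X\to N$ have degree $d>0$. If
$d=1$ or $c_1(N)^2\ge3$, then $\kappa=f^*c_1(N)$ is admissible.
\end{proposition}

\begin{proof}
Write $c_1=c_1(N)$. The map $f^*$ multiplies intersection numbers by $d$.
Since $b^+(X)=b^+(N)$, the orthogonal complement of $f^*H^2(N;\R)$ is negative
definite.

Suppose $d=1$. Then $\Lambda_X=f^*\Lambda_N\oplus\Lambda'$, where $\Lambda'$
is negative definite and unimodular of some rank $k'$. By Theorem A of the
Appendix, $\Lambda'$ has a characteristic vector $\xi$ with $\xi^2\ge-k'$
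(take $\xi=0$ if $k'=0$). The vector $c_0=\kappa+\xi$ is characteristic, and
by \eqref{noether}
\[
(c_0+2j\kappa)^2=(2j+1)^2c_1^2+\xi^2\ge\sigma(N)+8-k'=\sigma(X)+8 .
\]

Suppose $d\ge2$ and $c_1^2\ge3$, so that $\kappa^2\ge6$. By Lemma B of the
Appendix, it suffices to show that no $F\in\Lambda_X$ has $F^2=0$ and
$F\cdot\kappa=1$. Given such an $F$, let $G=f_!F\in\Lambda_N$ be its
push-forward, so that $G\cdot c_1=1$. The orthogonal projection of $F$ to
$f^*H^2(N;\R)$ is $f^*G/d$. As the complement is negative definite,
$G^2/d\ge F^2=0$. Since $c_1$ is characteristic, $G^2$ is odd, and so
$G^2\ge1$. The reverse Cauchy--Schwarz inequality in the Lorentzian space
$H^2(N;\R)$ now gives
\[
1=(G\cdot c_1)^2\ge G^2\,c_1^2\ge3,
\]
a contradiction.
\end{proof}

\subsection{K\"ahler targets}

\begin{theorem}\label{kahler}
Let $N$ be a K\"ahler surface of positive Ricci curvature, let $b^+(X)=1$, and
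let $f:X\to N$ have degree $d>0$. Suppose that $d=1$ or $c_1(N)^2\ge3$.

(i) If $\scal_X\ge h_f\,\scal_N\circ f$, then equality holds everywhere.

(ii) If $h_f\le1$ and $\scal_X\ge\scal_N\circ f$, then $f$ is a Riemannian
covering.
\end{theorem}

\begin{proof}
(i) The Ricci form $\rho$ of $N$ represents $2\pi c_1(N)$. At each point there
is an oriented orthonormal coframe with
\[
\rho=\rho_1\,e^1\wedge e^2+\rho_2\,e^3\wedge e^4,\qquad
\rho_1,\rho_2>0,\qquad \scal_N=2(\rho_1+\rho_2).
\]
Put $\beta_1=f^*(e^1\wedge e^2)$ and $\beta_2=f^*(e^3\wedge e^4)$. By
Proposition \ref{pullback}, we may apply Proposition \ref{progression} to
$\varphi=f^*\rho/2\pi$. We obtain $E$ with $\Index D_E>0$ and
\[
\cK_E=-\frac{it}{2}\big(\rho_1\gamma(\beta_1)+\rho_2\gamma(\beta_2)\big),
\qquad |t|\le1 .
\]
The forms $\beta_l$ are decomposable, so
$\|\gamma(\beta_l)\|=|\beta_l|\le h_f$ by \eqref{square}. Thus
$\cK_E\ge-\frac14h_f\,\scal_N\circ f$, and Lemma \ref{bochner} applies.

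(ii) By (i), $h_f=1$. The unit spinor $\psi$ of Lemma \ref{bochner} satisfies
$\langle\cK_E\psi,\psi\rangle=-(\rho_1+\rho_2)/2$. Since $\rho_1,\rho_2>0$,
this forces
\[
|t|=|\beta_1|=|\beta_2|=1,\qquad
it\,\gamma(\beta_1)\psi=it\,\gamma(\beta_2)\psi=\psi .
\]
Hence $\gamma(\beta_1-\beta_2)\psi=0$, and so $\beta_1^+=\beta_2^+$. The
self-dual part of a decomposable unit form has squared norm $\frac12$.
Therefore $\langle\beta_1^+,\beta_2^+\rangle=\frac12$.

Let $P$ denote the pull-back of two-forms at the given point. It has norm $1$
and preserves the length of $e^1\wedge e^2$, so $P^*P$ fixes $e^1\wedge e^2$.
It follows that $\langle\beta_1,\beta_2\rangle=0$, and hence
$\langle\beta_1^-,\beta_2^-\rangle=-\frac12$. Thus
\[
f^*\mathrm{vol}_N=\beta_1\wedge\beta_2
=\big(\langle\beta_1^+,\beta_2^+\rangle-\langle\beta_1^-,\beta_2^-\rangle\big)
\mathrm{vol}_X=\mathrm{vol}_X .
\]
By \eqref{isom}, $f$ is a local isometry, and so a Riemannian covering.
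\end{proof}

\subsection{A sharp K-area inequality}
The \emph{comass} $|\alpha|_*$ of a two-form at a point is the maximum of
$\alpha(v,w)$ over orthonormal pairs $v,w$.

\begin{theorem}\label{karea}
Let $b^+(X)=1$, and let $\alpha$ be a closed two-form with integral periods
and $\int_X\alpha\wedge\alpha>0$. Then
\[
\scal_X\le24\pi\,|\alpha|_*
\]
at some point of $X$. The constant $24\pi$ is optimal.
\end{theorem}

\begin{proof}
The class $\kappa=3[\alpha]$ has square at least $9$, and all its intersection
numbers are divisible by $3$. By Lemma B it is admissible. In a suitable
orthonormal coframe,
$\alpha=\lambda_1e^1\wedge e^2+\lambda_2e^3\wedge e^4$ with
$|\lambda_l|\le|\alpha|_*$. So $\|\gamma(\alpha)\|\le2|\alpha|_*$.
Proposition \ref{progression} with $\varphi=3\alpha$ gives $E$ with positive
index and $\cK_E\ge-6\pi|\alpha|_*$. By Lemma \ref{bochner}, the inequality
$\scal_X>24\pi|\alpha|_*$ cannot hold everywhere.

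For the Fubini--Study metric on $\CP^2$ with scalar curvature $24$, lines have
area $\pi$. Taking $\alpha$ to be the K\"ahler form divided by $\pi$ gives
equality at every point.
\end{proof}

\section{Maps with definite kernel}

We now deduce the result announced in the Introduction and illustrate it on
maps that violate \eqref{spin}.

\begin{theorem}\label{main}
Let $f:X\to N$ be a smooth map of nonzero degree between closed connected
oriented Riemannian four-manifolds, satisfying \eqref{definite}. Suppose that
$N$ has nonnegative curvature operator and positive Ricci curvature.

(i) If $\scal_X\ge h_f\,\scal_N\circ f$, then equality holds everywhere.

(ii) If $f$ is area non-increasing, $\scal_X\ge\scal_N\circ f$ and
$2\Ric_N<\scal_N$, then $f$ is a Riemannian covering.
\end{theorem}

\begin{proof}
The statement does not depend on the orientations, so we may assume that
$\deg f>0$. There is an orthogonal splitting
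$H^2(X;\R)=f^*H^2(N;\R)\oplus K$, where $K$ is Poincar\'e dual to $\ker f_*$.
Reversing both orientations if necessary, we may assume that $K$ is negative
definite. Then $b^+(X)=b^+(N)$.

By Bochner's method, $b_1(N)=0$ and all harmonic two-forms on $N$ are parallel
\cite{GM75}. If $b^+(N)>0$, a nonzero parallel self-dual form makes $N$ a
K\"ahler surface with the given orientation, and positivity of the Ricci
curvature gives $b^+(N)=1$. The same argument for the opposite orientation
gives $b^-(N)\le1$.

If $b^+(N)=0$, then $2\chi(N)+3\sigma(N)=4-b^-(N)>0$, and Theorem \ref{zero}
applies. If $b^+(N)=1$, then $c_1(N)^2=9-b^-(N)\ge8$ by \eqref{noether}, and
Theorem \ref{kahler} applies.
\end{proof}

\begin{corollary}\label{llarull}
Let $X$ be a closed connected oriented Riemannian four-manifold with definite
intersection form and $\scal_X\ge12$. Then every smooth area non-increasing
map of nonzero degree from $X$ to the unit sphere $S^4$ is an isometry.
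\end{corollary}

\begin{proof}
Apply Theorem \ref{main}(ii), and use that $S^4$ is simply connected.
\end{proof}

\begin{example}
Let $X$ be the connected sum of $k\ge1$ copies of $\overline{\CP^2}$, with any
metric, and let $f:X\to S^4$ have degree $d>0$. The manifold $X$ is simply
connected and not spin. Llarull's operator would have index
\[
\int_X\hat A(X)\Ch(f^*S^+_{S^4})=d+\frac k4,
\]
which need not be an integer. Let $c$ be the sum of the $k$ exceptional
classes. Then $c^2=\sigma(X)$, and the index \eqref{indexzero} of the
corrected operator is $d$. By Corollary \ref{llarull}, if $\scal_X\ge12$ then
$f$ strictly increases the area of some tangent plane.
\end{example}

\begin{example}
Let $X=\CP^2\#k\overline{\CP^2}$ with $k\ge1$, and let $f:X\to\CP^2$ be
homotopic to the blow-down. Let $H$ be the pull-back of the hyperplane class
and let $E_1,\dots,E_k$ be the exceptional classes. Here $\kappa=3H$, and the
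progression in the proof of Proposition \ref{pullback} can be taken to be
\[
c_j=3(2j+1)H+E_1+\dots+E_k,\qquad
\frac{c_j^2-\sigma(X)}8=\frac{9(2j+1)^2-1}{8}\ge1 .
\]
The metric on $X$ determines which $j$ is used. Give $\CP^2$ the
Fubini--Study metric of scalar curvature $24$. By Theorem \ref{kahler}, $f$ is
not area non-increasing for any metric with $\scal_X\ge24$.
\end{example}

\begin{remark}
The method uses the equality $b^+(X)=b^+(N)$ in an essential way. If
$b^+(X)>b^+(N)$, the self-dual harmonic part of $c_1(L)$ can in general no
longer be matched by a form pulled back from $N$. The simplest case left open
is that of maps $\CP^2\#\overline{\CP^2}\to S^4$.
\end{remark}

\section*{Appendix. Characteristic vectors in Lorentzian lattices}

Let $M$ be a nondegenerate integral lattice, with dual lattice
$M^*\subset M\otimes\mathbb{Q}$. A \emph{characteristic covector} is an
element $\xi\in M^*$ with $\xi\cdot v\equiv v^2\pmod2$ for all $v\in M$. The
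characteristic covectors form a coset of $2M^*$. The following theorem is due
to Elkies \cite{E95} for $n=1$ and to Owens and Strle \cite[Theorem 1]{OS12}
in general. We state it for negative definite lattices.

\begin{thmA}
Let $M$ be a negative definite integral lattice of rank $k\ge1$ with
$|\det M|=n$. Put $\varepsilon=1$ if $n$ is odd and $\varepsilon=0$ if $n$ is
even. Then $M$ has a characteristic covector $\xi$ with
\[
\xi^2\ge1-k-\frac{\varepsilon}{n}.
\]
The inequality can be made strict unless
$M\cong\langle-1\rangle^{k-1}\oplus\langle-n\rangle$.
\end{thmA}

\begin{lemB}
Let $\Lambda$ be a unimodular lattice of signature $(1,k)$, and let
$\kappa\in\Lambda$ satisfy $\kappa^2\ge5$. Suppose that no $F\in\Lambda$ has
$F^2=0$ and $F\cdot\kappa=1$. Then $\kappa$ is admissible.
\end{lemB}

\begin{proof}
Put $\sigma=1-k$. Write $\kappa=ma$ with $a$ primitive and $m\ge1$, and let
$n=a^2$. Since $\kappa^2\ge5$, we have $m\ge3$ if $n=1$.

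If $k=0$, then $n=1$. The vector $c_0=3a$ works, because $|3+2jm|\ge3$ for all
$j\in\Z$.

Let $k\ge1$. The lattice $M=a^\perp$ is negative definite of rank $k$, with
$|\det M|=n$. Let $\xi$ be given by Theorem A, with strict inequality if
possible. Since $\Lambda$ is unimodular and $M$ is primitive, the orthogonal
projection $\Lambda\to M^*$ is onto. It therefore maps the characteristic
vectors of $\Lambda$, which form a coset of $2\Lambda$, onto the
characteristic covectors of $M$. Choose a characteristic vector $c$ projecting
to $\xi$. For $l\in\Z$,
\[
c+2la=\frac{t_l}{n}\,a+\xi,\qquad t_l=c\cdot a+2ln\equiv n\pmod2 .
\]
Hence $t_l^2\ge\varepsilon$, and
\[
(c+2la)^2=\frac{t_l^2}{n}+\xi^2\ \ge\ \sigma+\frac{t_l^2-\varepsilon}{n}
\ \ge\ \sigma .
\]
Call $l$ \emph{bad} if $(c+2la)^2=\sigma$. A bad $l$ has $|t_l|=\varepsilon$.
So there is at most one bad $l$ if $n\ge2$, and there are at most two if
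$n=1$. There are none if the inequality for $\xi$ is strict.

If $m\ge2$, there are fewer than $m$ bad integers. Some residue class $l_0$
modulo $m$ then contains none of them, and $c_0=c+2l_0a$ works. If $m=1$ and
the inequality for $\xi$ is strict, then $c_0=c$ works.

It remains to treat the case $\kappa=a$ and
$M\cong\langle-1\rangle^{k-1}\oplus\langle-n\rangle$. The unimodular summand
splits off from $\Lambda$, so
\[
\Lambda=\langle-1\rangle^{k-1}\oplus U,\qquad a\in U,
\]
with $U$ unimodular of signature $(1,1)$. The sum $e$ of the standard basis
vectors of the first summand is characteristic there, and $e^2=\sigma$. It
suffices to find a characteristic vector $c'$ of $U$ with $(c'+2ja)^2>0$ for
all $j$, for then $c_0=e+c'$ works. There are two lattices $U$.

Suppose that $U$ is even. It has a basis of isotropic vectors $F_1,F_2$ with
$F_1\cdot F_2=1$ and $a=xF_1+yF_2$, where $x,y>0$. Since $x=a\cdot F_2$ and
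$y=a\cdot F_1$, the hypothesis gives $x,y\ge2$. For $c'=2F_1+2F_2$,
\[
(c'+2ja)^2=8(1+jx)(1+jy)>0\qquad\text{for all }j\in\Z .
\]

Suppose that $U$ is odd. It has an orthogonal basis $v,w$ with $v^2=1$,
$w^2=-1$ and $a\cdot v>0$. The vectors $F_1=v+w$ and $F_2=v-w$ are isotropic,
and $F_1\cdot F_2=2$. We have $2a=xF_1+yF_2$ with $x=a\cdot F_2>0$ and
$y=a\cdot F_1>0$. Again the hypothesis gives $x,y\ge2$. The case $x=y=2$ would
give $a=2v$, which is not primitive. Changing the sign of $w$ if necessary, we
may assume that $y\ge3$. The vector $c'=F_1+2F_2=3v-w$ is characteristic, and
\[
(c'+2ja)^2=4(1+jx)(2+jy)>0\qquad\text{for all }j\in\Z .\qedhere
\]
\end{proof}

\end{document}
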